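\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}

\title{Virtual Euler Classes of Taut Foliations and Contact Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a rational second cohomology class of a closed hyperbolic 3-manifold becomes, in some finite cover, the Euler class of a smooth taut foliation, or of a pair of tight contact structures of opposite signs, exactly when its dual Thurston norm is at most one. For classes of norm one, this is Yazdi's virtual Euler class one conjecture. Two auxiliary theorems, on Alexander polynomials and on paths of virtual fibrations, may be useful elsewhere.
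\end{abstract}

\tableofcontents

\section{Introduction}

Foliations and contact structures are the integrable and the nowhere integrable plane fields on a 3-manifold, and Anosov dynamics is one of the places where the two theories meet. Mitsumatsu \cite{Mit} and Eliashberg--Thurston \cite{ET} noticed that the weak foliations of an Anosov flow are accompanied by two tight contact structures of opposite signs. Mitsumatsu showed that such a pair bounds a Liouville structure on $[-1,1]\times M$. More recently, Hozoori \cite{Ho} characterized Anosov flows by a condition on the Reeb dynamics of the pair.

All of these plane fields contain the flow, so their Euler class is zero. Contact pairs themselves are more common. Every smooth taut foliation of a hyperbolic 3-manifold is approximated by one \cite{ET}, and Mitsumatsu's construction extends to those foliations which have no transverse invariant measure \cite{Ma,BM}. The existence problem in this subject therefore has a cohomological parameter: \emph{which classes are Euler classes of taut foliations, or of tight contact pairs?} This is already hard for the zero class \cite[Questions 9.1 and 9.2]{Ya}. Its relation to the existence of Anosov flows is discussed in \cite{BBMY}.

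The basic restriction is due to Thurston \cite{Th} for taut foliations and to Eliashberg \cite{El} for tight contact structures: the Euler class has dual Thurston norm at most one. Thurston conjectured a converse for integral classes of norm one. Gabai realized the vertices of the dual unit ball (see \cite{GY}), but Gabai and Yazdi \cite{GY,Ya} disproved the conjecture in general. Yazdi proposed that it should hold after passing to a finite cover. Liu \cite{Liu} proved this \emph{virtual Euler class one conjecture} under the hypothesis that certain Alexander polynomials do not vanish. We know of no earlier general realization result for classes of norm less than one. A foliation with such an Euler class has no compact leaf, so it cannot come from the usual constructions by sutured hierarchies.

\vskip0.4cm
\textbf{1.1. The main result:} We show that, up to finite covers, the inequality of Thurston and Eliashberg is the only restriction.

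\begin{mainthm}\label{A}
Let $M$ be a closed oriented hyperbolic 3-manifold and $w\in H^2(M;\Q)$. The following are equivalent:

(1) the dual Thurston norm of $w$ is at most one;

(2) some finite cover $\pi:M'\to M$ carries a cooriented $C^\infty$ taut foliation with Euler class $\pi^*w$;

(3) some finite cover $\pi:M'\to M$ carries a negative and a positive tight contact structure, both with Euler class $\pi^*w$.
\end{mainthm}

From now on $M$ is a closed connected oriented hyperbolic 3-manifold, plane fields are cooriented, and Euler classes have rational coefficients. A foliation is \emph{taut} if every point lies on a closed transversal.

The case of norm one is the virtual Euler class one conjecture. The case $w=0$ shows that every $M$ virtually has a taut foliation with trivial Euler class. The whole interior of the ball gives Liouville domains of Mitsumatsu's type.

\begin{corollary}\label{liouville}
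If $w$ has dual norm less than one, the contact structures in (3) can be chosen to form the boundary of a Liouville structure on $[-1,1]\times M'$.
\end{corollary}

We write the pullback of $w$ as a convex combination of Euler classes of fibrations. We then build a foliation on a long cyclic cover which agrees with each of these fibrations along a prescribed fraction of the cover. If the cyclic cover has no new rational homology, its Euler class is the required average. This way of averaging is due to Liu \cite{Liu}, who joins the different foliations along compact leaves. Our leaves run across the junctions. The mismatch is absorbed by commutators carried by handles of the leaves, a device familiar from flat bundles and from Gabai's constructions.

\vskip0.4cm
\textbf{1.2. Alexander polynomials:} When we pass between different fibered cones, the plane field changes near a link, and this link has to lift to the infinite cyclic cover. That cover must also have finite-dimensional homology. Call a non-zero rational class $\ell$ \emph{acyclic} if its infinite cyclic cover has finite-dimensional $H_1(\,\cdot\,;\Q)$, that is, if its Alexander polynomial is non-zero. The two requirements can be met together.

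\begin{mainthm}\label{B}
Given finitely many loops in $M$, there are a finite cover $M'$ and a subspace $V\subset H^1(M';\Q)$ of dimension at least 3 with the following properties. The classes in $V$ vanish on every loop that covers one of the given loops, and $V$ has a non-empty open subset of acyclic classes.
\end{mainthm}

\vskip0.2cm
\textbf{1.3. The space of virtual fibrations:} We also need to know that changes near links suffice to get from one fibration to another. This is a one-parameter version of Agol's virtual fibering theorem \cite{Ag08}. A more precise form is Theorem~\ref{connect}.

\begin{mainthm}\label{C}
In a suitable finite cover, any two given fibered classes of $M$ are joined by a path of classes, all but finitely many of which are fibered. Each exceptional class lies in the same Thurston cone as a norm minimizing surface whose guts are solid tori.
\end{mainthm}

\vskip0.2cm
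\textbf{Organization:} Section~\ref{s2} collects the background. In Section~\ref{s3} we construct the junctions and prove Theorem~\ref{A}, assuming Theorems~\ref{B} and~\ref{connect}. These are proved in Sections~\ref{s4} and~\ref{s5}, neither of which uses Section~\ref{s3}.

\section{The Thurston norm and wall forms}\label{s2}

Let $\|\cdot\|$ be the Thurston norm on $H^1(M;\R)$, put $\langle v,\phi\rangle=(v\cup\phi)[M]$, and let $B^*\subset H^2(M;\R)$ be the dual unit ball. Both unit balls are rational polytopes. A \emph{cone} is the relatively open cone over an open face of the unit ball of $\|\cdot\|$. Two cones are \emph{incident} if one lies in the closure of the other. On a top-dimensional cone $C$, the norm is given by a vertex $v_C$ of $B^*$. We use the following facts.

\begin{itemize}
\item[(F1)] Preimages of norm minimizing surfaces in finite covers are norm minimizing \cite{Ga}. Hence pulling back maps each cone into a single cone, preserves incidence, and preserves the dual norm.
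\item[(F2)] The classes of nonsingular closed 1-forms fill a union of top-dimensional cones, the \emph{fibered} cones. If $[\alpha]\in C$, then $e(\ker\alpha)=-v_C$ \cite{Th}. Cohomologous nonsingular closed forms are isotopic \cite{LB}. So the nonsingular closed forms with class in $C$ form a connected open set, and any two are joined in it by a polygonal path.
\item[(F3)] The group $\pi_1M$ is virtually compact special \cite{Ag13,Wi}. It virtually embeds in a right-angled Artin group and has infinite virtual first Betti number. Its finitely generated subgroups are separable and its cyclic subgroups are virtual retracts. Every rational class pulls back to the closure of a fibered cone in some finite cover \cite{Ag08}.
\end{itemize}

For $\phi\in H^1(M;\Q)$, let $D(\phi)=\{v\in B^*:\langle v,\phi\rangle=\|\phi\|\}$. These sets are the faces of $B^*$, with $D(0)=B^*$.

\begin{lemma}\label{average}
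Let $w$ be a rational point in the relative interior of $D(\phi)$, and let $\pi$ be a finite regular cover. Let $(v_i)$ be a finite family of rational points of $D(\pi^*\phi)$, permuted by the deck group, whose convex hull contains $\pi^*D(\phi)$. Then $\pi^*w$ is a convex combination of the $v_i$ in which all weights are positive and rational. In particular, $\pi^*w$ lies in the relative interior of $D(\pi^*\phi)$.
\end{lemma}

\begin{proof}
The barycenter of the family is invariant, so it equals $\pi^*\beta$ for some $\beta\in D(\phi)$. For small rational $\epsilon>0$ we have $w=\epsilon\beta+(1-\epsilon)w'$ with $w'\in D(\phi)$, and $\pi^*w'$ is a rational convex combination of the $v_i$. For the last claim, take the vertices of $D(\pi^*\phi)$.
\end{proof}

Let $R$ be a norm minimizing surface without sphere or torus components. Cut $M$ along $R$ and then along disjoint essential product annuli and product discs. The components which are not product sutured manifolds are the \emph{guts}, and we call this data a \emph{gut system} for $[R]$. Guts are irreducible and $\pi_1$-injective, and have non-trivial fundamental groups. The preimage of a gut system in a finite cover is a gut system. Gabai assigns to each gut $G$ a complexity $c(G)$ in a well-ordered set. These facts and the next proposition are in Friedl--Kitayama \cite[Sections 3 and 4]{FK}.

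\begin{proposition}[\cite{FK}]\label{guts}
Given a gut system for $[R]$ and an integral class $\psi$, there are $m\geq1$ and a gut system for $m[R]+\psi$ with the following properties. The class $[R]$ lies in the closure of the cone containing $m[R]+\psi$. Up to isotopy, each old gut $G$ is either kept, or replaced by finitely many guts inside $G$ of smaller complexity. It is kept only if $\psi$ vanishes on $G$.
\end{proposition}

A gut with abelian fundamental group is a solid torus. We call a cone \emph{elementary} if some class in it has a gut system consisting of solid tori. The empty system is allowed, so fibered cones are elementary.

\begin{definition}
A \emph{wall form} is a form $a=df$, with $f:M\to\R/\Z$, satisfying the following conditions.

(1) Its zero set is a possibly empty link of essential loops in $f^{-1}(0)$, called the \emph{cores}. Near each core there are coordinates $(z,\theta)\in D^2\times S^1$ in which $f=\operatorname{Re}(z^pe^{iq\theta})$ with $p\geq2$.

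(2) The components of $f^{-1}(0)$ minus the cores, called the \emph{pages}, are $\pi_1$-injective and have negative Euler characteristic.

(3) The other level sets are norm minimizing surfaces. Their components are the \emph{regular leaves}.

\noindent A wall form is \emph{ample} if every core is non-zero in $H_1(M;\Q)$ and every page has genus at least two. A closed 1-form $b$ is \emph{admissible} for $a$ if near each core it is a non-zero constant multiple of $d\theta$.
\end{definition}

\begin{lemma}\label{wall}
Every elementary cone contains the class of a wall form $a$. The pullback of $a$ to some finite cover, and to every further one, is ample. Every class which is non-zero on all the cores has an admissible representative $b$, and $a+sb$ is nonsingular for small $s>0$.
\end{lemma}

\begin{proof}
The manifold $M$ cut along $R$ is a union of sutured solid tori and a product $\Sigma\times[-\frac12,\frac12]$, glued along the sutures. Since $M$ is irreducible and atoroidal, disc and annulus components of $\Sigma$ can be absorbed into the solid tori. Solid tori which are products can be absorbed into the product part. Each remaining solid torus has parallel non-meridional sutures. It is therefore isomorphic to $\{|\operatorname{Re}\zeta|,|\operatorname{Im}\zeta|\leq\frac12\}$, where $\zeta=z^pe^{iq\theta}$ and $p\geq2$. Let $f$ be $\operatorname{Re}\zeta$ there, and the projection to the interval on the product part.

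Each page has a finite cover of genus at least two. By (F3), there is a finite regular cover of $M$ whose pages cover these, and in which the cores are non-zero in homology.

A closed form can be made a multiple of $d\theta$ near each core by adding an exact form. The form $a$ vanishes on the generator of the circle action $(z,\theta)\mapsto(e^{-iq\tau}z,\theta+p\tau)$, while $d\theta$ does not. So $a+sb\neq0$ near the cores. Away from them, $a$ dominates.
\end{proof}

\section{Junctions in cyclic covers and the realization of Euler classes}\label{s3}

Fix a primitive class $\ell\in H^1(M;\Z)$. Let $M_\infty$ be its infinite cyclic cover and $t$ the positive generator of the deck group. Forms on $M$ and their pullbacks are denoted by the same letter. We call a closed 1-form $a$ \emph{compatible} with $\ell$ in either of the following cases.
\begin{itemize}
\item[(i)] The form $a$ is nonsingular and $[a]\notin\R\ell$. Here there are no cores, and every closed form counts as admissible.
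\item[(ii)] The form $a$ is an ample wall form, $\ell$ vanishes on the cores, and $\ell$ restricts non-trivially to each regular leaf.
\end{itemize}
The cores lift to loops in $M_\infty$, and $\ker a$ foliates their complement. A \emph{box} is an embedded copy of $P\times[0,1]$ in this complement, in which each $P\times\{z\}$ lies in a leaf. Here $P$ is a surface of genus two with one boundary component.

\begin{lemma}\label{boxes}
Let $a$ be compatible with $\ell$, and let $K\subset M_\infty$ be a compact set disjoint from the cores.

(1) Every point of $M_\infty$ off the cores lies on a closed transversal to $\ker a$.

(2) There are an open union of leaves $W\supset K$ and finitely many disjoint boxes in $W$, such that every leaf of $W$ contains some $P\times\{z\}$ with $0<z<1$.
\end{lemma}

\begin{proof}
A loop made of leafwise paths and at least one positive transverse arc can be tilted into a closed transversal. We call such a loop a staircase.

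\emph{Case (i).} Let $\varphi^\tau$ be the flow of a vector field on $M$ on which $a$ equals $1$. If $a=dh$ on some cover, the flow identifies that cover with $h^{-1}(0)\times\R$. So the leaves of $M_\infty$ are parametrized by $\R/\Pi$, where $\Pi=a(\pi_1M_\infty)\neq0$, and $\varphi^\tau$ and $t$ act on them by translations. Fix $c>0$ in $\Pi$. Then $\varphi^c$ preserves each leaf, which gives a staircase through every point.

We claim that the leaves have infinite genus. Each is diffeomorphic to $L=h^{-1}(0)$ in the cover with group $N=\ker[a]\cap\ker\ell$. The deck group of this cover is $\Z^r$ with $r\geq2$, and $h$ is within bounded distance of a non-zero linear function on $\Z^r$. Paths on which $h$ is bounded are pushed into $L$ by the flow with bounded distortion. Hence $L$ is quasi-isometric to $\R^{r-1}$, so it is non-compact and has at most two ends. On the other hand, a non-trivial finitely generated normal subgroup of infinite index in $\pi_1M$ is a closed surface group \cite{HJ}. So $\pi_1L=N$ is not finitely generated, and the claim follows.

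Thus there is a box $B=\varphi^{[0,\eta]}(P)$. Consider the boxes $\varphi^{k\eta/3}(B)$ for $0\leq k\leq 3c/\eta+1$. Their interiors meet every leaf, and still do so after each is shifted by a small amount in $\R/c\Z$. There are arbitrarily large $m$ for which $t^m$ acts by such a small shift. Moving the boxes by suitable powers of $t$ makes them disjoint. Take $W=M_\infty$.

\emph{Case (ii).} The components of $M\setminus f^{-1}(0)$ are products of a regular leaf and an interval. Form a directed graph with these regions as vertices and the pages as edges, and give each page the positive weight $-\chi$. At a vertex, the incoming and the outgoing weights both add up to $-\chi$ of the regular leaf. So every edge lies on a directed cycle, and every point off the cores lies on a staircase in $M$. Take a multiple of the staircase and insert a loop in a regular leaf, so that $\ell$ vanishes on the result. It then lifts to $M_\infty$, which proves (1).

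The product regions have finitely many preimage components in $M_\infty$, and a power $t^m$ preserves each regular leaf. Pages and regular leaves in $M_\infty$ are cyclic covers of surfaces of genus at least two, so they have genus at least two. Choose finitely many pages, including those that meet $K$ and one at each end of each product region. Let $W$ be the union of these pages and all regular leaves. Put disjoint thin boxes around the chosen pages. The leaves of $W$ which miss the interiors of these boxes form a compact family of regular leaves. Cover this family by finitely many boxes inside the product regions, and make all boxes disjoint using powers of $t^m$.
\end{proof}

Choose a lift $\tilde\gamma\subset M_\infty$ of each core $\gamma$. Fix a smooth function $\kappa:M_\infty\to[0,1]$ which is $0$ near the negative end and near the loops $t^k\tilde\gamma$ with $k<0$, and is $1$ near the positive end and near the loops $t^k\tilde\gamma$ with $k\geq0$.

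\begin{proposition}\label{junction}
Let $a$ be compatible with $\ell$, let $b_-,b_+$ be admissible, and put $u=(1-\kappa)b_-+\kappa b_+$. For all small $s>0$ there is a $C^\infty$ foliation $\mathcal J$ of $M_\infty$ with the following properties.

(1) The plane field $T\mathcal J$ equals $\ker(a+su)$ outside a compact set, and is homotopic to it by a compactly supported homotopy.

(2) Every point lies on a closed transversal to $\mathcal J$, of uniformly bounded diameter.
\end{proposition}

We call $\mathcal J$ a \emph{junction} from $a+sb_-$ to $a+sb_+$.

\begin{proof}
The form $du$ has compact support disjoint from the cores. Apply Lemma~\ref{boxes} with $K=\operatorname{supp}du$. Let $A$ be the union of the open annuli $\partial P\times(0,1)$ of the boxes, and let $X$ be the union of $A$ and the complement of the boxes in $W$. Then $X$ is a 3-manifold with boundary $A$. Since $\partial P$ is connected, every leaf of $W$ meets $X$ in a connected surface. This surface has non-empty boundary by Lemma~\ref{boxes}(2).

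\emph{Step 1: $H_1(X,A;\R)$ is spanned by embedded arcs lying in leaves.} A relative cycle is homotopic to a concatenation of leafwise paths and short transverse arcs. Every point of $X$ is joined to $A$ inside its leaf. So a short enough transverse arc slides along the leaves into $A$, and is homologous modulo $A$ to a difference of two leafwise paths. The cycle is therefore a sum of relative cycles in individual leaves. The first homology of a connected surface relative to its non-empty boundary is spanned by embedded arcs. After pushing finitely many such arcs into distinct nearby leaves, we may also take them to be disjoint.

\emph{Step 2: an integrable form on $X$.} Multiply $u$ by a cutoff function, so that the resulting form $u_1$ vanishes near the boxes and equals $u$ outside a compact subset of $W$. Then $du_1$ defines a class in $H^2_c(X;\R)\cong H_1(X,A;\R)$. By Step 1,
$$du_1=\sum_ic_i\tau_i+d\beta,$$
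where $\beta$ has compact support in $X$ and the $\tau_i$ are Thom forms of disjoint leafwise arcs $\delta_i$. Choose disjoint tubes around the arcs, with coordinates $(x,y,z)$ such that $x$ runs along $\delta_i$ and $a=dz$. We may take $\tau_i=d\vartheta_i$ in the tube, where $\vartheta_i$ is a 1-form in the variables $y,z$ alone. There $u_1-\beta-c_i\vartheta_i$ is closed, hence equal to some $dh_i$. Subtract from $u_1-\beta$ the differentials of cutoffs of the $h_i$. This gives a form $u_2$ with $du_2=\sum c_i\tau_i$, and with $u_2=c_i\vartheta_i$ on a smaller tube containing the support of $\tau_i$.

The form $\alpha=a+su_2$ satisfies $\alpha\wedge d\alpha=0$ on $X$. Indeed, it is closed outside the smaller tubes, and inside them it involves only two variables. It equals $a+su$ outside a compact subset of $W$. We extend it by $a+su$ over $M_\infty\setminus W$, where $du=0$. For small $s$ it is nowhere zero, as in Lemma~\ref{wall}. Near the faces $P\times\{0,1\}$ of the boxes it equals $a$.

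\emph{Step 3: filling the boxes.} On each annulus $\partial P\times[0,1]$, the form $\alpha$ defines a foliation transverse to the vertical segments. Its holonomy is a compactly supported diffeomorphism of $(0,1)$. Every such diffeomorphism is a product of two commutators of compactly supported diffeomorphisms \cite{BIP,Ts}. Since $P$ has genus two, the foliation extends over the box, transverse to the vertical segments and horizontal near the two faces. This defines $\mathcal J$.

Choose a vector field off the cores which is positively transverse to $\ker a$ and vertical in the boxes. For small $s$, both $T\mathcal J$ and $\ker(a+su)$ are positively transverse to it on the compact set where they may differ. This proves (1).

\emph{Step 4: transversals.} Let $Y$ be the complement of small standard open neighborhoods of the boxes and the cores. In each of these neighborhoods, $\mathcal J$ is transverse to a fibration by intervals or circles, and every leaf reaches the boundary. So it suffices to find transversals through the points of $Y$.

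By Lemma~\ref{boxes}(1), each such point lies on a staircase for $\ker a$. Removing the boxes neither disconnects nor empties any leaf. We can therefore slide the short transverse arcs of the staircase out of the boxes and rejoin them outside the boxes. This gives a closed transversal to $\ker a$ which misses the boxes and the cores. By compactness, and by periodicity near the ends, these transversals can be chosen with bounded diameter, uniformly transverse, and at a definite distance from the cores. For small $s$ they are transverse to $\mathcal J$.
\end{proof}

Given Theorems~\ref{B} and~\ref{connect}, we can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{A}]
The implication (2)$\Rightarrow$(3) is the theorem of Eliashberg--Thurston \cite{ET}. The implication (3)$\Rightarrow$(1) follows from Eliashberg's inequality \cite{El} and (F1). We prove (1)$\Rightarrow$(2). We will repeatedly replace $M$ by a finite cover and $w$ by its pullback.

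\emph{Step 1: the fibrations to be averaged.} We may assume that $b_1(M)\geq2$ and that $\pi_1M$ embeds in a right-angled Artin group. Choose a rational class $\phi$, possibly zero, such that $w$ lies in the relative interior of $D(\phi)$. By (F3) and Lemma~\ref{average}, we may also assume that $\phi$ lies in the closure of a fibered cone.

Theorem~\ref{connect} gives a regular cover $\pi$ and a finite set $\mathcal S$ of elementary cones. For each $\sigma\in\mathcal S$, choose a wall form $a_\sigma$ with class in $\sigma$. The conclusions of Theorem~\ref{connect} persist in further covers which are regular over $M$, so we may assume that all the $a_\sigma$ are ample.

Let $\mathcal C$ be the set of top-dimensional cones whose closure contains a member of $\mathcal S$. If $\sigma\subset\overline C$, choose an admissible $b$ for $a_\sigma$ with $[b]\in C$. For small $s>0$, the form $a_\sigma+sb$ is nonsingular and its class lies in $C$. Hence every $C\in\mathcal C$ is fibered. Since $\mathcal S$ is connected under incidence, so is the bipartite graph formed by $\mathcal S$ and $\mathcal C$.

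The vertices $v_C$, for $C\in\mathcal C$, lie in $D(\pi^*\phi)$ and are permuted by the deck group. Let $v_\tau$ be a vertex of $D(\phi)$. Some $C\in\mathcal C$ has $\pi^*\tau\subset\overline C$. The average of $v_C$ over the deck group is the pullback of a point of $B^*$ which agrees with the norm on $\tau$, so it is $\pi^*v_\tau$. Thus Lemma~\ref{average} applies. After renaming the cover $M$, we have
\begin{equation}\label{weights}
w=\sum_{C\in\mathcal C}\rho_Cv_C,\qquad \rho_C\in\Q_{>0},\qquad\sum\rho_C=1.
\end{equation}

Choose a walk $C_0,\sigma_1,C_1,\dots,\sigma_m,C_m$ in the bipartite graph which visits all of $\mathcal C$, and write $a_j=a_{\sigma_j}$. Choose admissible forms $b_j^\pm$ and $s_0>0$ such that, for $0<s\leq s_0$, the forms $a_j+sb_j^-$ and $a_j+sb_j^+$ are nonsingular with classes in $C_{j-1}$ and $C_j$ respectively. By (F2), join $a_j+s_0b_j^+$ to $a_{j+1}+s_0b_{j+1}^-$ by a polygonal path of nonsingular closed forms. Together with the segments $\{a_j+sb_j^\pm:0<s\leq s_0\}$, this gives finitely many segments of nonsingular closed forms.

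\emph{Step 2: the cyclic direction.} Apply Theorem~\ref{B} to the cores of the $a_j$, and pull everything back. From now on we only use \eqref{weights} as a relation among the Euler classes of our forms. Since $\dim V\geq3$, there is a primitive acyclic class $\ell\in V$ which lies in none of the planes spanned by the classes along one of our segments, and is not proportional to the class of any regular leaf.

By Milnor's duality theorem \cite{Mi}, $H_2(M_\infty;\Q)$ is spanned by a surface dual to $\ell$. A regular leaf is non-zero in the homology of $M$, so it cannot lift to $M_\infty$. Hence all the $a_j$, and all the forms on our segments, are compatible with $\ell$.

Replace $M$ by a finite cyclic cover $M_\infty/t^k$, so that the only root of unity among the eigenvalues of the new generator $t$ on $H_1(M_\infty;\Q)$ is $1$. Compatibility is preserved. Now $1+t+\dots+t^{n-1}$ is invertible on $H_1(M_\infty;\Q)$ for every $n$. By the Wang sequence, $M_n=M_\infty/t^n$ has the same first Betti number as $M$. Thus
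\begin{equation}\label{iso}
\pi_n^*:H^2(M;\Q)\longrightarrow H^2(M_n;\Q)\quad\text{is an isomorphism for every }n.
\end{equation}

\emph{Step 3: a chain of forms.} Call two nonsingular closed forms \emph{adjacent} if they can be written as $a+sb_-$ and $a+sb_+$ in such a way that Proposition~\ref{junction} provides junctions in both directions. Each form on one of our segments is adjacent to all nearby forms on that segment: take $b_-=0$, and let $b_+$ be parallel to the segment. For small $s$, the form $a_j+sb_j^-$ is adjacent to $a_j+sb_j^+$. By compactness, there is a finite chain $\alpha_0,\dots,\alpha_r$ of consecutively adjacent forms whose Euler classes $e_i$ include all the $-v_C$ in \eqref{weights}, and no others. Splitting the weights, we get
$$-w=\sum_{i=0}^r\rho_ie_i,\qquad\rho_i\in\Q_{>0},\qquad\sum\rho_i=1.$$

\emph{Step 4: the foliation.} Take $n$ so that all the $n\rho_i$ are large even integers, and put $N_i=n(\rho_i+\dots+\rho_r)$ for $1\leq i\leq r$. Translate the junction from $\alpha_{i-1}$ to $\alpha_i$ by $t^{-N_i/2}$, and the junction from $\alpha_i$ back to $\alpha_{i-1}$ by $t^{N_i/2}$. The compact sets in Proposition~\ref{junction}(1) are then far apart. So the junctions fit together into a smooth foliation $\mathcal F$ of $M_n$, which runs through
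$$\alpha_0,\alpha_1,\dots,\alpha_r,\dots,\alpha_1,\alpha_0.$$
For large $n$, every point still lies on one of the transversals of Proposition~\ref{junction}(2). Hence $\mathcal F$ is taut.

It remains to compute the Euler class. Write $\alpha_{r-1}=a+sb_-$ and $\alpha_r=a+sb_+$. Up to homotopy, $\ker\alpha_r$ is obtained from $\ker\alpha_{r-1}$ by modifications in small tubes around the cores of $a$. Therefore
$$e_r-e_{r-1}=\sum_\gamma d_\gamma\,\mathrm{PD}[\gamma],$$
where the integer $d_\gamma$ depends only on the modification near $\gamma$. If $a$ is nonsingular, the sum is empty.

By Proposition~\ref{junction}(1), along the stretch containing the two innermost junctions $T\mathcal F$ is homotopic to $\ker\big(a+s((1-\kappa')b_-+\kappa'b_+)\big)$. The function $\kappa'$ equals $1$ near exactly $N_r$ lifts of each core and $0$ near the others. Replacing $\kappa'$ by $0$ undoes the modification at those lifts. This subtracts $N_r(e_r-e_{r-1})$ from the transfer of the Euler class to $M$. What remains is the plane field associated with the shorter chain $\alpha_0,\dots,\alpha_{r-1}$. By induction,
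$$(\pi_n)_*\,e(T\mathcal F)=ne_0+\sum_{i=1}^rN_i(e_i-e_{i-1})=n\sum_{i=0}^r\rho_ie_i=-nw.$$
Since $(\pi_n)_*\pi_n^*$ is multiplication by $n$, \eqref{iso} gives $e(T\mathcal F)=-\pi_n^*w$. Reversing the coorientation finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{liouville}]
Suppose that $\mathcal F$ has a transverse invariant measure. By Sacksteder's theorems \cite{Sa}, it either has a compact leaf or is topologically conjugate to the foliation of a nonsingular closed form. In both cases its Euler class has dual norm one \cite{Th}, contrary to the hypothesis. So there is no such measure. By \cite[Proposition 4.4]{Ma}, a negative and a positive contact structure approximating $\mathcal F$ then bound a Liouville structure on $[-1,1]\times M'$; see also \cite[Section 1.2]{BM}.
\end{proof}

\section{Harmonic forms and acyclic classes}\label{s4}

This section proves Theorem~\ref{B}. We kill high powers of the given loops and show that the first $L^2$-Betti number of the resulting cover is too small to be non-zero. Approximation and integrality were combined for other Dehn fillings by Petrosyan--Sun \cite{PS}. Here the allowed values are the multiples of $1/n$, so we need a rate of convergence. We obtain it by the method of Sarnak--Xue \cite{SX}.

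Let $\Gamma=\pi_1M$. We may assume that the loops represent a non-empty family $\gamma_1,\dots,\gamma_k$ of generators of pairwise non-conjugate maximal cyclic subgroups. Let $N_n$ be the normal closure of the elements $\gamma_i^n$, and put $\Gamma_n=\Gamma/N_n$. We use four known results.

\begin{itemize}
\item[(D1)] For all sufficiently divisible $n$, the group $\Gamma_n$ is non-elementary hyperbolic and virtually compact special \cite{Os,Wi,AGM}. Each of its finite subgroups is conjugate into the image of some $\langle\gamma_i\rangle$ \cite{DG}, so has order dividing $n$.
\item[(D2)] Virtually compact special groups satisfy the strong Atiyah conjecture \cite{Sc}. So the $L^2$-Betti numbers of a $\Gamma_n$-cover of a finite complex lie in $\frac1n\Z$.
\item[(D3)] Greendlinger's lemma \cite[Lemma 6.6]{Ol} holds in the following form. There is $C_0$ such that, for large $n$, every $x\in\HH^3$ and every $g\in N_n\setminus\{1\}$, there are a conjugate $h$ of some $\gamma_i^{\pm n}$ and a subsegment $[p,q]\subset[x,gx]$ with these properties. The subsegment stays within $C_0$ of the axis of $h$ and points in its direction, and $\frac34l_h\leq d(p,q)\leq l_h$, where $l_h$ is the translation length of $h$.
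\item[(D4)] Let $G$ be a finitely generated RFRS group, and let $C_*$ be a complex of finitely generated free $\Q G$-modules whose $L^2$-Betti numbers vanish in degrees $0$ and $1$. Then there are a finite index subgroup $H\leq G$ and a non-empty open set $U\subset H^1(H;\R)$ such that, for every $\psi\in U$, the homology of $C_*$ over the Novikov ring of $(\Q H,\psi)$ vanishes in degrees $0$ and $1$ \cite[Theorem 5.2]{Ki}.
\end{itemize}

Below, $C$ and $c$ denote positive constants which depend only on $M$ and the $\gamma_i$, as do the terms $O(1)$. Fix $x\in\HH^3$ and write $|g|=d(x,gx)$. The neighborhood of radius $j$ of a segment of length at most $2R$, with $R\geq1$, has volume at most $CRe^{2j}$.

\begin{lemma}\label{series}
Let $R=n^2$ and $Z=\sum e^{-|g|}$, where the sum is over $g\in N_n$ with $|g|\leq2R$. For large $n$, we have $Z-1\leq Cn^4e^{-cn}$.
\end{lemma}

\begin{proof}
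For $g\neq1$, take $h,p,q$ from (D3) and put $g'=h^{-1}g\in N_n$. Since $d(hp,q)\leq l_h/4+O(1)$,
$$d(x,p)+d(p,g'x)\leq d(x,p)+d(hp,q)+d(q,gx)\leq|g|-l_h/2+O(1).$$
Let $\delta$ be the distance from the axis of $h$ to $[x,g'x]$. By hyperbolicity, the left-hand side is at least $|g'|+2\delta-O(1)$. Therefore
$$|g|\geq|g'|+2\delta+cn-O(1).$$
In particular, $|g'|\leq2R$ and $\delta\leq R$ when $n$ is large.

The element $g$ is determined by $g'$ and $h$. A unit ball meets boundedly many axes of conjugates of the $\gamma_i$. So for fixed $g'$, at most $CRe^{2j}$ elements $h$ have $j\leq\delta<j+1$. Summing over $g'$ and $j$ gives $Z-1\leq Z\cdot CR^2e^{-cn}$, and the claim follows.
\end{proof}

\begin{proposition}\label{betti}
The first $L^2$-Betti number of the $\Gamma_n$-cover $\HH^3/N_n\to M$ is $O(n^{-2})$. It therefore vanishes for all large and sufficiently divisible $n$.
\end{proposition}

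\begin{proof}
We begin with a mean value formula, as in \cite{BD}. Let $(r,\vartheta)$ be polar coordinates about $x$, let $v$ be a unit vector at $x$, and put
$$F=\Big(\coth r-\frac r{\sinh^2r}\Big)\langle v,\vartheta\rangle.$$
This function is harmonic, with gradient $\frac23v$ at $x$. It satisfies $|dF|\leq Ce^{-r}$ and $\nu:=\int_{B(x,R)}|dF|^2\geq cR$. Let $\psi$ equal $\frac2{3\nu}dF$ on $B(x,R)$, and $0$ elsewhere. A closed and coclosed 1-form $\omega$ on $\HH^3$ is the differential of a harmonic function. Expanding that function in spherical harmonics gives
$$\omega(v)=\int_{\HH^3}\langle\omega,\psi\rangle.$$

Now let $\omega$ be an $L^2$ harmonic 1-form on $\HH^3/N_n$. It is closed and coclosed, so $\omega(v)$ is its $L^2$ product with $\Psi=\sum_{g\in N_n}g^*\psi$. Unfolding gives
$$\|\Psi\|_{L^2}^2\leq\frac C{R^2}\sum_{g\in N_n,\ |g|\leq2R}\ \int_{B(x,R)}e^{-d(x,y)-d(gx,y)}\,dy.$$
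For $g=1$, the integral is at most $CR$. In general, a point $y$ at distance $\delta$ from $[x,gx]$ satisfies $d(x,y)+d(gx,y)\geq|g|+2\delta-O(1)$. By the volume bound, the integral is at most $CR^2e^{-|g|}$. Taking $R=n^2$ and using Lemma~\ref{series}, we obtain
$$\|\Psi\|_{L^2}^2\leq C/R+C(Z-1)\leq Cn^{-2}.$$

Let $(\omega_j)$ be an orthonormal basis of the $L^2$ harmonic 1-forms. Bessel's inequality gives $\sum_j|\omega_j(x)|^2\leq3Cn^{-2}$ at every point $x$. By Dodziuk's theorem \cite{Do}, the first $L^2$-Betti number is the integral of this function over $M$. The last assertion follows from (D1) and (D2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Fix $n$ as in Proposition~\ref{betti}. The group $\Gamma_n$ is infinite, so the zeroth $L^2$-Betti number also vanishes. Being non-elementary hyperbolic and virtually special, $\Gamma_n$ has a finite index RFRS subgroup $G$ with $b_1(G)\geq3$. Apply (D4) to the cellular chain complex of $\HH^3/N_n$.

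Let $M'$ be the cover corresponding to $H$, and let $V\subset H^1(M';\Q)$ be the pullback of $H^1(H;\Q)$. A loop covering some $\gamma_i$ has finite order in $H$, so $V$ vanishes on it. Let $\psi\in U$ be rational, and rescale it to be integral. The Novikov ring maps to $\Q((t))$ by $h\mapsto t^{\psi(h)}$. A free complex which is exact in degrees $0$ and $1$ remains so after any change of rings. Hence $H_1(M';\Q((t)))=0$. The first homology of the infinite cyclic cover is therefore a finitely generated torsion $\Q[t^{\pm1}]$-module, and $\psi$ is acyclic.
\end{proof}

\section{The space of virtual fibrations}\label{s5}

We now prove the statement used in Step 1 of the proof of Theorem~\ref{A}.

\begin{theorem}\label{connect}
Suppose that $b_1(M)\geq2$ and that $\pi_1M$ embeds in a right-angled Artin group. Let $\phi$ be a rational class, possibly zero, in the closure of a fibered cone. Then there are a finite regular cover $\pi:M'\to M$ and a finite set $\mathcal S$ of elementary cones of $M'$ such that:

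(1) $\mathcal S$ is invariant under the deck group and connected under incidence;

(2) $\pi^*\phi$ lies in the closure of every member of $\mathcal S$;

(3) if $\tau$ is a top-dimensional cone of $M$ with $\phi\in\overline\tau$, then $\pi^*\tau$ lies in the closure of some member of $\mathcal S$.
\end{theorem}

Agol's proof of virtual fibering \cite{Ag08,FK} alternates between perturbing a class and passing to an abelian cover in which the guts lift. A path of classes has to cross cones of codimension one. There the available abelian covers come from a hyperplane of $H^1$ rather than from all of it. The first lemma shows that such covers still make progress.

Let $\Gamma$ be a finitely generated subgroup of a right-angled Artin group, and let $Y_\Gamma$ be the corresponding cover of the Salvetti complex. Its hyperplanes are embedded and cooriented, and crossing hyperplanes have distinct commuting labels. Every non-trivial conjugacy class of $\Gamma$ is represented by a \emph{reduced loop}, meaning a closed edge path labelled by a cyclically reduced word.

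For a reduced loop $c$, let $d(c)$ be the number of pairs of edges of $c$ whose hyperplanes are equal, plus the number of pairs whose hyperplanes are equal or cross. This number cannot increase when $c$ is lifted to a closed loop of the same length in a cover.

\begin{lemma}\label{corank}
Let $c$ be a reduced loop representing a non-trivial element of $[\Gamma,\Gamma]$, and let $q$ be a prime greater than its length. Let $H\subset H^1(\Gamma;\Q)$ be a subspace of codimension at most one, and let $\Gamma'$ be the common kernel of the reductions modulo $q$ of the integral classes in $H$. Then every lift $c'$ of $c$ to $Y_{\Gamma'}$ has $d(c')<d(c)$.
\end{lemma}

\begin{proof}
Suppose that $d(c')=d(c)$. Then pairs of edges with equal hyperplanes, or with crossing hyperplanes, keep that relation in $c'$.

Let $\mathcal H$ be the set of hyperplanes crossed by $c$. Each $D\in\mathcal H$ defines a class $\varphi_D\in H^1(\Gamma;\Z)$ which vanishes on $c$. Counting signed crossings of $D$ along $c$ therefore defines a height function $h_D$ on the successive vertices of $c$. For an edge $e$ of $c$, let $h_D(e)$ be the height of its endpoint on the negative side of its own hyperplane. Differences of heights are smaller than $q$ in absolute value.

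The vectors $\lambda\in\Z^{\mathcal H}$ with $\sum\lambda_D\varphi_D\in H$ form a saturated sublattice of corank at most one. Its reduction modulo $q$ is the annihilator of some $\tau\in\mathbb F_q^{\mathcal H}$, possibly zero. For $\lambda$ in this annihilator, the cocycle $\sum\lambda_D\varphi_D$ has a primitive modulo $q$ on $Y_{\Gamma'}$. An edge path along one side of a hyperplane $E$ crosses only hyperplanes which cross $E$. Moreover, the negative sides of two crossing hyperplanes have a vertex in common. We deduce:
\begin{itemize}
\item[(a)] If $e,e'$ are dual to the same $E$, then modulo $q$ the vector $(h_D(e')-h_D(e))_D$ agrees with a multiple of $\tau$ in all coordinates $D$ that do not cross $E$, including $D=E$.
\item[(b)] If $e,e'$ are dual to crossing hyperplanes, $D$ is disjoint from both, and $\tau_D=0$, then $h_D(e)=h_D(e')$.
\end{itemize}

An \emph{arch} of $E$ is a segment of $c$ between two consecutive crossings of $E$ with opposite signs. Every $E\in\mathcal H$ has one. Since $c$ is reduced, every arch of $E$ crosses a hyperplane disjoint from $E$.

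Suppose that $\tau_E=0$. By (a), all crossings of $E$ occur at the same height, so $h_E$ takes just two values. Applying (a) to a hyperplane $D\in\mathcal H$ disjoint from $E$ shows that all its crossings occur at the same value of $h_E$. We say that $D$ lies on that \emph{side} of $E$. Both sides contain hyperplanes, because both contain arches. Call a side of $E$ \emph{null} if $\tau_D=0$ for every $D$ on it.

There is a null side. To see this, take a shortest arch among all hyperplanes, say of $E$. Inside it, each hyperplane is crossed with a constant sign. So across this arch $h_D$ changes for some $D$ disjoint from $E$, while $h_E$ does not. The multiple of $\tau$ in (a) is therefore non-zero, and $\tau_E=0$. If $B$ lies on the side of $E$ not containing this arch, then $h_B$ does not change across the arch, so $\tau_B=0$.

Now choose a null side, of some hyperplane $E$, which contains as few hyperplanes as possible. Let $B$ lie on it, and consider the side of $B$ not containing $E$. Any $B'$ on this side is disjoint from $E$, by (b). It is crossed inside an arch of $B$ in which $E$ is not crossed, so it lies on the same side of $E$ as $B$. This side of $B$ is thus null and does not contain $B$. It has fewer hyperplanes, which is a contradiction.
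\end{proof}

Fix an embedding of $\pi_1M$ in a right-angled Artin group. A \emph{node} is a pair $(M',\sigma)$. Here $M'$ is the cover given by a finite index subgroup of $\pi_1M$, and $\sigma$ is a cone of $M'$ whose closure contains the pullback of $\phi$. We allow two kinds of \emph{moves} between nodes.
\begin{itemize}
\item[(I)] Replace $\sigma$ by a cone whose closure contains it.
\item[(II)] Choose finitely many integral classes in the span of $\sigma$, and reduce each modulo a positive integer. Pass to the cover given by their common kernel, and to the cone containing the pullback of $\sigma$.
\end{itemize}
Moves of type (II) commute with all moves, in the following sense.
\begin{itemize}
\item[($*$)] If $x\to x'$ has type (II) and $x\to y$ is any move, there are a node $y'$, a move $y\to y'$ of type (II), and a move $x'\to y'$.
\end{itemize}
Indeed, by (F1) we can use the same cover if $x\to y$ has type (I), and the intersection of the two subgroups if it has type (II).

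For a gut $G\subset M'$ with non-abelian fundamental group, let $d(G)$ be the least value of $d$ on the reduced loops in $Y_{\pi_1M'}$ which represent non-trivial elements of $[\pi_1G,\pi_1G]$. Order the pairs $(c(G),d(G))$ lexicographically. The \emph{height} of a gut system is the largest such pair, or $-\infty$ if all its guts are solid tori. The height of a node is the least height of a gut system for a class in $\sigma$. Heights form a well-ordered set, and the nodes of height $-\infty$ are the elementary ones.

\begin{lemma}\label{height}
Moves do not increase the height. If $\sigma$ is not elementary and has codimension at most one, some move of type (II) decreases it.
\end{lemma}

\begin{proof}
Start with a gut system of least height. For a move of type (I), apply Proposition~\ref{guts} with $\psi$ in the new cone.

For type (II), suppose that an integral class $\psi$ in the span of $\sigma$ is non-zero on some gut. Proposition~\ref{guts} gives another gut system for a class in $\sigma$, with no greater height and a smaller multiset of complexities. This can happen only finitely often, so we may assume that the span of $\sigma$ vanishes on all guts. Then all guts lift homeomorphically under any move of type (II). Their complexities $c$ are unchanged, and $d$ does not increase.

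If $\sigma$ has codimension at most one, apply Lemma~\ref{corank} with $H$ the span of $\sigma$ and with $q$ large. Then $d$ drops for every lift of every gut which is not a solid torus.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{connect}]
Consider the equivalence relation on elementary nodes generated by moves between elementary nodes. We assign to every node $x$ an equivalence class $[x]$, in such a way that $[x]$ is invariant under moves and is the class of $x$ when $x$ is elementary. We proceed by induction on the height. Suppose that this has been done for heights less than $o$, and consider the nodes of height at most $o$.

Call such a node $x$ \emph{reducible} if some move $x\to x'$ of type (II), possibly trivial, reaches a height less than $o$. In that case put $[x]=[x']$. Let $x\to y$ be any move, and take $y'$ as in ($*$). Then $y'$ has height less than $o$, so $y$ is reducible, and $[y']=[x']$ by induction. When $y$ is a second choice of $x'$, this shows that $[x]$ is well defined. For general $y$, it shows that $[x]$ is invariant under moves that start at reducible nodes.

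Now let $x=(M',\sigma)$ be any node of height at most $o$. By Lemma~\ref{height}, all cones of codimension at most one whose closure contains $\sigma$ are reducible. These cones are connected under incidence, so they share one class. We define $[x]$ to be that class. This agrees with the earlier definition when $x$ is reducible, and it is invariant under moves of type (I). For a move $x\to x'$ of type (II), choose a move $x\to y$ of type (I) to a top-dimensional cone. The move $x'\to y'$ in ($*$) then has type (I), so
$$[x]=[y]=[y']=[x'].$$
This completes the induction.

All nodes over $M$ itself have the same class. If $\phi\neq0$, they are all reached from the cone containing $\phi$. If $\phi=0$, the cones of $M$ are connected under incidence because $b_1(M)\geq2$. One of these nodes is a fibered cone $C_0$, which is elementary.

By Lemma~\ref{height}, each top-dimensional cone $\tau$ in (3) leads in finitely many moves to an elementary node. The closure of its cone contains the pullback of $\tau$. This node is equivalent to $(M,C_0)$, so the two are joined by a finite chain of moves, forward or backward, between elementary nodes.

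Let $M'$ be a regular cover of $M$ which covers all the manifolds in these finitely many chains. Pullbacks of elementary cones lie in elementary cones. In $M'$, the two ends of a move of type (II) give the same cone, and the two ends of a move of type (I) give incident cones. We obtain a set of elementary cones which is connected under incidence and satisfies (2) and (3). It includes the cone containing $\pi^*C_0$, which is fixed by the deck group. So the union $\mathcal S$ of its deck translates is still connected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
After passing to a cover, apply Theorem~\ref{connect} with $\phi=0$. Pass to a further cover in which each member of $\mathcal S$ has an ample wall form. By (3), the pullbacks of the two given classes lie in members of $\mathcal S$. The union of the cones whose closure contains a member of $\mathcal S$ is open and connected. These cones are elementary by Proposition~\ref{guts}, and the top-dimensional ones are fibered by Lemma~\ref{wall}. A generic polygonal path in this union has the required properties.
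\end{proof}

\begin{thebibliography}{BBMY}
\small
\bibitem[Ag08]{Ag08} I. Agol, \emph{Criteria for virtual fibering}, J. Topol. 1 (2008).
\bibitem[Ag13]{Ag13} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).
\bibitem[AGM]{AGM} I. Agol, D. Groves, J. Manning, \emph{An alternate proof of Wise's Malnormal Special Quotient Theorem}, Forum Math. Pi 4 (2016).
\bibitem[BBMY]{BBMY} F. B\'eguin, C. Bonatti, B. Ma, B. Yu, \emph{Construction of Anosov flows on fibered hyperbolic 3-manifolds}, arXiv:2603.06105.
\bibitem[BM]{BM} J. Bowden, T. Massoni, \emph{Topological invariance of Liouville structures for taut foliations and Anosov flows}, arXiv:2510.15325.
\bibitem[BD]{BD} J. Brock, N. Dunfield, \emph{Norms on the cohomology of hyperbolic 3-manifolds}, Invent. Math. 210 (2017).
\bibitem[BIP]{BIP} D. Burago, S. Ivanov, L. Polterovich, \emph{Conjugation-invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. 52 (2008).
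\bibitem[DG]{DG} F. Dahmani, V. Guirardel, \emph{Recognizing a relatively hyperbolic group by its Dehn fillings}, Duke Math. J. 167 (2018).
\bibitem[Do]{Do} J. Dodziuk, \emph{De Rham--Hodge theory for $L^2$-cohomology of infinite coverings}, Topology 16 (1977).
\bibitem[El]{El} Y. Eliashberg, \emph{Contact 3-manifolds twenty years since J. Martinet's work}, Ann. Inst. Fourier 42 (1992).
\bibitem[ET]{ET} Y. Eliashberg, W. Thurston, \emph{Confoliations}, University Lecture Series 13, AMS, 1998.
\bibitem[FK]{FK} S. Friedl, T. Kitayama, \emph{The virtual fibering theorem for 3-manifolds}, Enseign. Math. 60 (2014).
\bibitem[Ga]{Ga} D. Gabai, \emph{Foliations and the topology of 3-manifolds}, J. Differential Geom. 18 (1983).
\bibitem[GY]{GY} D. Gabai, M. Yazdi, \emph{The fully marked surface theorem}, Acta Math. 225 (2020).
\bibitem[HJ]{HJ} J. Hempel, W. Jaco, \emph{Fundamental groups of 3-manifolds which are extensions}, Ann. of Math. 95 (1972).
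\bibitem[Ho]{Ho} S. Hozoori, \emph{Strongly adapted contact geometry of Anosov 3-flows}, arXiv:2410.21208.
\bibitem[Ki]{Ki} D. Kielak, \emph{Residually finite rationally solvable groups and virtual fibring}, J. Amer. Math. Soc. 33 (2020).
\bibitem[LB]{LB} F. Laudenbach, S. Blank, \emph{Isotopie de formes ferm\'ees en dimension trois}, Invent. Math. 54 (1979).
\bibitem[Liu]{Liu} Y. Liu, \emph{A criterion for virtual Euler class one}, preprint (2024).
\bibitem[Ma]{Ma} T. Massoni, \emph{Taut foliations and contact pairs in dimension three}, preprint (2024).
\bibitem[Mi]{Mi} J. Milnor, \emph{Infinite cyclic coverings}, Conference on the Topology of Manifolds, Prindle, Weber \& Schmidt, 1968.
\bibitem[Mit]{Mit} Y. Mitsumatsu, \emph{Anosov flows and non-Stein symplectic manifolds}, Ann. Inst. Fourier 45 (1995).
\bibitem[Ol]{Ol} A. Olshanskii, \emph{On residualing homomorphisms and $G$-subgroups of hyperbolic groups}, Internat. J. Algebra Comput. 3 (1993).
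\bibitem[Os]{Os} D. Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. 167 (2007).
\bibitem[PS]{PS} N. Petrosyan, B. Sun, \emph{$L^2$-Betti numbers of Dehn fillings}, arXiv:2412.16090.
\bibitem[Sa]{Sa} R. Sacksteder, \emph{Foliations and pseudogroups}, Amer. J. Math. 87 (1965).
\bibitem[SX]{SX} P. Sarnak, X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. 64 (1991).
\bibitem[Sc]{Sc} K. Schreve, \emph{The strong Atiyah conjecture for virtually cocompact special groups}, Math. Ann. 359 (2014).
\bibitem[Th]{Th} W. Thurston, \emph{A norm for the homology of 3-manifolds}, Mem. Amer. Math. Soc. 59 (1986).
\bibitem[Ts]{Ts} T. Tsuboi, \emph{On the uniform perfectness of diffeomorphism groups}, Adv. Stud. Pure Math. 52 (2008).
\bibitem[Wi]{Wi} D. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Studies 209, Princeton, 2021.
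\bibitem[Ya]{Ya} M. Yazdi, \emph{On Thurston's Euler class-one conjecture}, Acta Math. 225 (2020).
\end{thebibliography}

\end{document}
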